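\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,parskip,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\newcommand{\SLE}{\mathrm{SLE}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}

\title{Disjoint optimizers at positive density and $\SLE_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study last passage percolation on $\Z^2$ with a positive density of paths. Every edge has room for one path, except for an arbitrarily small fraction of edges whose capacity is random. In this regime the role of the geodesic is played by the curve along which an optimizer reroutes to make room for more flow. For a large class of i.i.d.\ weights, and for almost every density and direction, we show that there is a unique stationary optimizer and a unique infinite rerouting curve from each vertex. After a linear change of coordinates, this curve converges to whole-plane $\SLE_2$. In particular, the limit is conformally invariant and does not depend on the weight distribution.

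No solvability is assumed. The proofs rest on a Burke-type identity, valid for general weights on any finite graph, which turns the environment into independent uniform variables together with a weighted uniform spanning tree.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{From one path to many}

Orient each edge of $\Z^2$ up or to the right, and give the edges i.i.d.\ weights. Among all families of $k$ disjoint directed paths with prescribed endpoints, pick the one of largest total weight. For $k=1$ this is a geodesic in last passage percolation (LPP). In general it is called a \textbf{disjoint optimizer}. Dauvergne and Zhang \cite{DZ} found the scaling limit of optimizers in Brownian LPP for fixed $k$. They become optimizers in the directed landscape of \cite{DOV}. Their weights produce the Airy line ensemble, which in turn determines the landscape on a strip \cite{DV}.

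Two restrictions are built into that theory: the weights are exactly solvable, and the paths occupy a vanishing fraction of space. This paper is about general weights and a positive density of paths.

To see what should replace the geodesic, compare the optimizers with $k$ and $k+1$ paths. They differ along a single curve, the augmenting path of combinatorial optimization. It runs forwards along newly used edges and backwards along abandoned ones, and its weight is the increment of the multi-path last passage value. For $k=0$ it is the usual geodesic. At positive density it can move in all directions, so there is no reason to expect KPZ scaling. Simulations of dimer and interface models of this type give it a dimension close to $5/4$ \cite{Mid,SKSR,CFG}. This is the dimension of $\SLE_2$, although the numerical evidence for SLE itself is mixed.

We prove that the limit is $\SLE_2$ as soon as a positive fraction of the edges, however small, are partly blocked.

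\subsection{Optimizers at positive density}

Each edge $e$, directed from $e^-$ to $e^+$, has a \textbf{weight} $w_e$ and a \textbf{capacity} $u_e$. All these variables are independent, and are distributed as $w$ and $u$ respectively. Set
$$
\bar F(p)=\p(w\ge p),\qquad \bar G(t)=\p(u\ge t).
$$
We make the following assumptions throughout.
\begin{itemize}
\item[(W)] The weight $w$ has a density $f$ which is positive and continuous on an open interval and vanishes elsewhere. Moreover, $\E|w|<\infty$ and $\E\sup_{p\le w} f(p)/\bar F(p)<\infty$.
\item[(U)] The capacity $u$ lies in $(0,1]$. On $(0,1)$ it has a density $g$ which extends to a positive continuous function on $[0,1]$. Any remaining mass is an atom at $1$.
\end{itemize}
Assumption (W) holds for exponential, Gaussian and log-normal weights, for gamma weights of shape at least $1$, and for Pareto weights with finite mean. For (U), the example to keep in mind has $u=1$ with probability $1-\epsilon$ and $u$ uniform on $(0,1)$ otherwise, for any $\epsilon\in(0,1]$.

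A \textbf{flow} is a real function $j$ on the edges whose inflow and outflow agree at every vertex. It is \textbf{admissible} if $0\le j\le u$. A flow with values in $\{0,1\}$ is a union of edge-disjoint bi-infinite directed paths. An admissible flow is the same kind of object, except that paths may split to get past the partly blocked edges.

We call a random flow \textbf{stationary} if its joint law with the environment is translation invariant. It may use extra randomness. Let $e_1,e_2$ be the horizontal and vertical edges leaving the origin. For a stationary function $a$ on the edges, write $\av{a}=\E[a_{e_1}+a_{e_2}]$ for its mean per unit area.

\begin{definition}
The \textbf{flux} of a stationary flow is the vector $(\E j_{e_1},\E j_{e_2})$. Let $\cS$ be the set of fluxes of stationary admissible flows. For $s\in\cS$, let $\sigma(s)$ be the maximum of $\av{wj}$ over stationary admissible flows of flux $s$. A flow attaining this maximum is an \textbf{optimizer of flux $s$}.
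\end{definition}

The flux records both the density and the direction of the paths. By taking mixtures and weak limits, we see that $\cS$ is convex and compact, that optimizers exist, and that $\sigma$ is concave and upper semicontinuous. The set $\cS$ has nonempty interior, see Appendix \ref{A:interior}.

Given an admissible flow $j$, an \textbf{augmenting path} is a lattice path that crosses an edge $e$ forwards only if $j_e<u_e$, and backwards only if $j_e>0$. Its weight is the sum of $w_e$ over the forward steps minus the sum over the backward steps. An \textbf{augmenting geodesic} is a self-avoiding augmenting path whose finite segments all have maximal weight among augmenting paths with the same endpoints. When $j=0$ these are the geodesics of LPP.

\begin{theorem}\label{T:unique}
For Lebesgue almost every $s\in\cS$, there is exactly one optimizer of flux $s$, and it is a function of $(w,u)$. Almost surely, each vertex $x$ is the starting point of exactly one infinite augmenting geodesic $\gamma_x$ for this optimizer. Any two of these coalesce, and there are no bi-infinite augmenting geodesics.
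\end{theorem}

\subsection{The scaling limit}

Take radial $\SLE_2$ in the disc of radius $R$, from a uniform boundary point to $0$, and trace it backwards. As $R\to\infty$ this converges to a curve from $0$ to $\infty$, \textbf{whole-plane $\SLE_2$}, see \cite[Section 6.6]{Law05}. It is a simple curve of Hausdorff dimension $5/4$ \cite{Bef}.

We compare curves in the usual local topology. Let $\varrho$ be the uniform distance modulo increasing reparametrization, let $\gamma^r$ be the curve $\gamma$ stopped when its modulus first reaches $r$, and set
$$
d(\gamma,\tilde\gamma)=\int_0^\infty e^{-r}\min\big(1,\varrho(\gamma^r,\tilde\gamma^r)\big)\,dr.
$$
Our main result is the following.

\begin{theorem}\label{T:main}
Assume (W) and (U). For Lebesgue almost every $s\in\cS$, there is a deterministic invertible $2\times2$ matrix $M$ such that as $\delta\to0$, the curve $\delta M\gamma_0$ converges in law to whole-plane $\SLE_2$.
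\end{theorem}

The weight distribution, the capacity distribution and the flux affect the limit only through $M$.

We should be clear about what is not proven. The case $u\equiv1$ remains open: our estimates degenerate as $\epsilon\to0$. We do not identify the exceptional set of fluxes or compute $M$, and we treat one geodesic rather than the whole geodesic tree.

\subsection{A Burke property for general weights}

Theorem \ref{T:main} comes from an exact identity which has nothing to do with planarity. Let $G$ be a finite connected directed graph with edge set $E$ and no loops. Give it weights and capacities as above, and fix real \textbf{tolls} $b_e$. Let $j$ be the admissible flow that maximizes $\sum_e(w_e-b_e)j_e$, and define the sets of \textbf{free} and \textbf{fractional} edges
$$
T=\{e:0<j_e<u_e\},\qquad K=\{e:0<j_e<1\}.
$$
Almost surely $j$ is unique and $T$ consists of one spanning tree in each component of $K$ (Lemma \ref{L:generic}). For $e\in K$, define the \textbf{price} $p_e$ by letting $p_e-b_e$ be the signed sum of $w-b$ along the path in $T$ from $e^-$ to $e^+$. For $e\notin K$, set $p_e=w_e$.

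\begin{theorem}\label{T:burke}
The random variables
$$
q_e=\bar G(j_e)\bar F(p_e),\qquad e\in E,
$$
are independent and uniform on $(0,1)$. The pair $(j,p)$ is almost surely a function of $q$. Given $q$, the set $T$ is a weighted uniform spanning tree in each component of $K$, with conductances
\begin{equation}\label{E:conductance}
c_e=\frac{\bar G(j_e)f(p_e)}{g(j_e)\bar F(p_e)}.
\end{equation}
\end{theorem}

As in Burke's theorem for exponential LPP \cite{BCS}, a nonlocal optimization returns independent variables. Here this happens for general weights. Moreover, $j$ is recovered from $q$ by maximizing a \emph{strictly} concave function, whereas the original problem is linear. One quick consequence is uniform curvature of the limit shape $\sigma$.

\begin{corollary}\label{C:concave}
There is a constant $\kappa>0$ such that $\sigma(s)+\kappa|s|^2$ is concave on $\cS$.
\end{corollary}

\subsection{More related work}

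Basu, Ganguly, Hammond and Hegde \cite{BGHH} found scaling exponents in $k$ for disjoint optimizers in solvable models. For general weights, even differentiability of the single-path limit shape is a very recent result \cite{JRS}. In physics, a positive density of disjoint paths is a standard model of a planar glass; see \cite{MSK} for recent numerics.

Schramm \cite{Sch} introduced SLE to describe loop-erased random walk and the uniform spanning tree, and Lawler, Schramm and Werner \cite{LSW} proved convergence. We use the extension to planar graphs by Yadin and Yehudayoff \cite{YY}, together with the invariance principle of \cite{KV,DFGW}. In those works the curve is built from a random walk. Our curve is a deterministic function of the disorder, and the work lies in finding a walk and showing that it is diffusive.

It is classical that optimal flows are described by spanning trees. Caracciolo, Sicuro and Sportiello \cite{CSS} study such trees for the assignment problem and discuss their conjectural relation with SLE. The closest precedent that we know for Theorem \ref{T:burke} is Mordant's central limit theorem for the mean-field assignment problem \cite{Mor}. He changes variables from costs to dual potentials and obtains a sum over directed trees. Our Lemma \ref{L:density} is a computation of the same kind. Randomness in the capacities is what makes our trees undirected, and hence our walk reversible. The idea of reading a determinant as the Jacobian of a map to independent noise is familiar from dimensional reduction \cite{PS}, and the strictly concave problem that we obtain is a monotone network in the sense of Minty \cite{Min}.

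\subsection{Outline of the paper and a primer about the proofs}

Section \ref{S:burke} proves Theorem \ref{T:burke}. The density of $(j,p,T)$ is a product over edges, and its sum over $T$ is exactly the Jacobian of $(j,p)\mapsto q$.

This suggests that $\gamma_0$ is a loop-erased walk among the conductances \eqref{E:conductance}. The difficulty is that these conductances are strongly dependent and vanish off $K$. When $\epsilon$ is small, it is not even clear that $K$ percolates. We get around this in Section \ref{S:stationary} without any percolation estimate. As a function of $q$, the optimal flow is Lipschitz in the toll, so it has a derivative at almost every toll. That derivative is a flow of finite energy carried by the edges of positive conductance. For almost every $s$, such flows can transport mass in every direction.

In Section \ref{S:geometry} we use their level lines to build circuits at all large scales, and deduce Theorem \ref{T:unique}. In Section \ref{S:sle} the same flows show that the walk has a nondegenerate Brownian limit, and the circuits let us compare $\gamma_0$ with a loop-erased walk in a large disc.

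\section{Optimal flows on finite graphs}\label{S:burke}

\subsection{Networks and spanning trees}

A \textbf{network} is a graph with conductances $c_e$, where edges of conductance $0$ are regarded as absent. We write $\nabla h(e)=h(e^+)-h(e^-)$ and $\cE(h)=\sum_ec_e\nabla h(e)^2$, and $\cE(h,h')$ for the associated bilinear form. By a \textbf{spanning forest} of a finite graph we mean a choice of one spanning tree in each component. The \textbf{UST} of a finite network is a spanning forest chosen with probability proportional to the product of its conductances.

We use the following standard facts, see \cite[Chapters 4 and 10]{LP} and \cite{BLPS}.
\begin{enumerate}[label=(T\arabic*),nosep]
\item The path in the UST from $x$ to $y$ is distributed as the loop erasure of the network random walk from $x$ stopped at $y$.
\item The probability that $e$ is in the UST is $c_e$ times the effective resistance between its endpoints.
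\item Conditioning an edge to be present or absent amounts to contracting or deleting it. Identifying vertices makes the UST stochastically smaller.
\item If all components of an infinite network are recurrent, then the free and wired USTs of an exhaustion have the same limit. We also call it the UST. It has one tree in each component.
\item For a connected subgraph of $\Z^2$ with bounded faces, the complement of the free limit is the wired limit on the planar dual, with conductances $1/c_e$.
\end{enumerate}

\subsection{The law of the optimal flow}

We work in the setting of Theorem \ref{T:burke}. Flows are orthogonal to gradients. By linear programming duality, an admissible flow $j$ is optimal if and only if there is a function $\phi$ on the vertices such that $\rho=b+\nabla\phi$ satisfies
\begin{equation}\label{E:slack}
w_e\ge\rho_e\ \text{ whenever } j_e>0,\qquad w_e\le\rho_e\ \text{ whenever } j_e<u_e.
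\end{equation}

\begin{lemma}\label{L:generic}
Almost surely, the optimal flow is unique, $T$ is a spanning forest of $K$, and every $\rho$ satisfying \eqref{E:slack} agrees with $p$ on $K$.
\end{lemma}

\begin{proof}
Almost surely, the signed sum of $w-b$ around every cycle is nonzero. Fix an optimal $j$ and a corresponding $\rho$. Then the set $\{w=\rho\}$ is a forest, and it contains $T$. Any other admissible flow $j'$ satisfies
\begin{equation}\label{E:gap}
\sum_e(w_e-b_e)(j_e-j'_e)=\sum_e|w_e-\rho_e|\,|j_e-j'_e|.
\end{equation}
So if $j'$ is optimal, then $j-j'$ is a flow supported on a finite forest, and is therefore zero.

Suppose that an edge of $K$ joins two different components of $T$, where isolated vertices count as components. The net flow out of either component is zero. Every edge on its boundary carries $0$ or its full capacity, and at least one of them is fractional. Hence a nonempty signed sum of capacities lying in $(0,1)$ is an integer. This has probability zero. The last claim follows since $\nabla\phi=w-b$ on $T$.
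\end{proof}

Fix a partition $E=K\sqcup O\sqcup Z$. Let $X$ be the affine space of pairs $(j,p)\in\R^E\times\R^E$ such that $j$ is a flow equal to $1$ on $O$ and to $0$ on $Z$, and $p-b$ agrees with a gradient on $K$. We ignore partitions for which $X$ is empty.

For every spanning forest $S$ of $K$, the values
$$
(j_e: e\in K\setminus S),\qquad (p_e:e\in S\cup O\cup Z)
$$
form a system of $|E|$ affine coordinates on $X$. The changes of coordinates have integer matrices in both directions, so they all define the same Lebesgue measure on $X$. Let $X_+\subset X$ be the set where $0<j<1$ on $K$ and where some $\rho=b+\nabla\phi$ satisfies
\begin{equation}\label{E:Xplus}
\rho=p\ \text{ on }K,\qquad \rho\le p\ \text{ on }O,\qquad \rho\ge p\ \text{ on }Z.
\end{equation}
Note that $X_+$ does not depend on any choice of forest. Finally, set
$$
\alpha_e=\bar G(j_e)f(p_e),\qquad \beta_e=g(j_e)\bar F(p_e).
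$$

\begin{lemma}\label{L:density}
Consider the event that the optimal flow is fractional on $K$, equals $1$ on $O$ and $0$ on $Z$, and has $T=S$. On this event, $(j,p)$ has density
\begin{equation}\label{E:density}
\one_{X_+}\prod_{e\in S\cup O\cup Z}\alpha_e\prod_{e\in K\setminus S}\beta_e
\end{equation}
on $X$. Given $(j,p,T)$, the capacity of an edge $e\in T$ has the law of $u$ conditioned on $u>j_e$.
\end{lemma}

\begin{proof}
Let $(j,p)$ be the point of $X$ with coordinates $j=u$ on $K\setminus S$ and $p=w$ on $S\cup O\cup Z$. By \eqref{E:slack} and Lemma \ref{L:generic}, up to a null set the event occurs exactly when $(j,p)\in X_+$ and
$$
u>j\ \text{ on } S,\qquad u=1\ \text{ on } O,\qquad w\ge p\ \text{ on } K\setminus S.
$$
In that case $(j,p)$ consists of the optimal flow and its prices. The coordinates contribute the factors $g(j_e)$ and $f(p_e)$. The three displayed conditions involve the remaining independent variables. They contribute the factors $\bar G(j_e)$ and $\bar F(p_e)$, where we note that $\bar G(1)=\p(u=1)$ and $\bar G(0)=1$.
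\end{proof}

\subsection{The smoothed problem}

An edge facing a price $p$ would like to carry $u\one(w\ge p)$, and this is at least $t>0$ with probability $\bar G(t)\bar F(p)$. We now replace this random step function by one of the level curves of $\bar G(t)\bar F(p)$.

For $q\in(0,1)$, let $m(q)=\max\{t\in[0,1]:\bar G(t)\ge q\}$. Define
$$
P_q(t)=\bar F^{-1}\big(q/\bar G(t)\big)\quad\text{for } 0\le t<m(q),\qquad \Phi_q(t)=\int_0^tP_q\quad\text{for } 0\le t\le m(q).
$$
The substitution $y=q/\bar G(t)$ shows that $\Phi_q$ is finite. By Fubini's theorem,
\begin{equation}\label{E:Phi-int}
\int_0^1\max_t|\Phi_q(t)|\,dq\le\int_0^1\bar G(t)\,dt\cdot\E|w|<\infty.
\end{equation}
For $0<t<m(q)$, differentiation gives
$$
\Phi_q''(t)=-\frac1{c(q,t)},\qquad\text{where}\quad c(q,t)=\frac{\bar G(t)f(P_q(t))}{g(t)\bar F(P_q(t))}.
$$
The function $c$ is positive and continuous on the open set $\{0<t<m(q)\}=\{0<t<1,\ q<\bar G(t)\}$. We set $c=0$ elsewhere. With this convention, $c(q_e,j_e)$ equals the conductance \eqref{E:conductance} on $K$ and vanishes off $K$. Since $\bar F(P_q(t))\ge q$,
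\begin{equation}\label{E:cbar}
c(q,t)\le\bar c(q):=\frac{1}{\min g}\ \sup_{p:\,\bar F(p)\ge q}\frac{f(p)}{\bar F(p)},\qquad\text{and}\qquad\int_0^1\bar c(q)\,dq<\infty
\end{equation}
by (W). Integrating over $q\le\bar F(p)$ also shows that $f$ is bounded.

Call a flow \textbf{$q$-admissible} if $0\le j_e\le m(q_e)$ for all $e$.

\begin{lemma}\label{L:smooth}
Let $(j,p)\in X_+$, and suppose that $q_e=\bar G(j_e)\bar F(p_e)$ lies in $(0,1)$ for all $e$. Then $j$ is the unique maximizer of $\sum_e\big(\Phi_{q_e}(j_e)-b_ej_e\big)$ among $q$-admissible flows.
\end{lemma}

\begin{proof}
The flow $j$ is $q$-admissible since $q_e\le\bar G(j_e)$. Take $\rho$ as in \eqref{E:Xplus}. If $0\le t<j_e$, then $q_e/\bar G(t)<\bar F(p_e)$, so $P_{q_e}(t)>p_e\ge\rho_e$. Similarly, if $j_e<t<m(q_e)$ then $P_{q_e}(t)<p_e\le\rho_e$. Thus $j_e$ is the unique maximizer of $\Phi_{q_e}(t)-\rho_et$ on $[0,m(q_e)]$. Now sum over $e$ and use that $\rho-b$ is orthogonal to all flows.
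\end{proof}

\begin{proof}[Proof of Theorem \ref{T:burke}]
By Lemma \ref{L:density}, given $(j,p)$ the probability that $T=S$ is proportional to $\prod_{e\in S}\alpha_e/\beta_e$. So $T$ is the UST with conductances \eqref{E:conductance}. Also, $(j,p)$ has density
$$
\Delta=\prod_{e\notin K}\alpha_e\ \sum_S\ \prod_{e\in S}\alpha_e\prod_{e\in K\setminus S}\beta_e
$$
on $X_+$, where $S$ ranges over the spanning forests of $K$. It remains to study the Lipschitz map $Q:(j,p)\mapsto q$.

\textbf{Step 1: The Jacobian of $Q$ is $\Delta$.} Almost everywhere on $X_+$ we have $-dq_e=\alpha_e\,dp_e+\beta_e\,dj_e$, with $dj_e=0$ off $K$. Expand the wedge product of these forms. There is one term for each $S\subset K$, in which we pick $dp_e$ on $S$ and $dj_e$ on $K\setminus S$. If $S$ contains a cycle, then the forms $dp_e$ on that cycle are linearly dependent. If $S$ misses a nonempty cut of $K$, then the forms $dj_e$ on that cut are linearly dependent. Hence only spanning forests contribute, and each contributes its monomial in $\Delta$ with a sign $\pm1$.

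To see that the signs agree, treat $\alpha_e,\beta_e$ as arbitrary positive numbers. If a tangent vector $(\dot j,\dot p)$ satisfies $\alpha\dot p+\beta\dot j=0$, then
$$
0=\sum_{e\in K}\dot j_e\dot p_e=-\sum_{e\in K}(\beta_e/\alpha_e)\dot j_e^2,
$$
so $\dot j=\dot p=0$. Thus the determinant never vanishes for positive $\alpha,\beta$, and has constant sign. Each monomial dominates the others for a suitable choice of $\alpha,\beta$, so all signs are equal.

\textbf{Step 2: $Q$ is injective.} Consider the union, over all partitions of $E$, of the sets $X_+\cap\{\Delta>0\}$. On this union $q\in(0,1)^E$. By Lemma \ref{L:smooth}, $q$ determines $j$. It therefore determines the partition and all the values $\bar F(p_e)$. Since $\Delta>0$, we have $f(p_e)>0$ off $K$ and on some spanning forest of $K$. On these edges $\bar F(p_e)$ determines $p_e$, and this determines all of $p$.

By the area formula, the law of $q$ is Lebesgue measure restricted to a subset of $(0,1)^E$. This is a probability measure, so $q$ is uniform. By Step 2, conditioning on $q$ is the same as conditioning on $(j,p)$.
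\end{proof}

\section{The stationary problem}\label{S:stationary}

We now return to $\Z^2$. We view a vector $v\in\R^2$ as the function $v_e=v\cdot(e^+-e^-)$ on edges. For a toll $b\in\R^2$, a \textbf{$b$-optimizer} is a stationary admissible flow that maximizes $\av{(w-b)j}$. The maximal value is
$$
\sigma^*(b)=\max_{s\in\cS}\big(\sigma(s)-b\cdot s\big).
$$

\subsection{Local limits}

Let $\Lambda_n=[-n,n]^2\cap\Z^2$. Form the graph $G_N$ by taking the edges with an endpoint in $\Lambda_{N-1}$ and identifying all vertices outside $\Lambda_{N-1}$. Every flow on $\Z^2$ restricts to a flow on $G_N$.

Let $j^N,q^N,c^N,T^N$ be the objects of Theorem \ref{T:burke} on $G_N$ with toll $b$, where $c^N_e=c(q^N_e,j^N_e)$. Seen from a uniformly chosen vertex of $\Lambda_{N-1}$, the collection $(w,u,j^N,q^N,c^N,T^N)$ is tight in the product topology. We call any subsequential limit
$$
(w,u,j,q,c^*,T)
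$$
a \textbf{local limit}. It is stationary, $(w,u)$ has the original law, and the $q_e$ are i.i.d.\ uniform. The flow $j$ is both admissible and $q$-admissible.

\begin{lemma}\label{L:limit}
In any local limit, $j$ is a $b$-optimizer. It also maximizes $\av{\Phi_q(j)-bj}$ among $q$-admissible flows that are stationary jointly with $q$. The expected optimal value on $G_N$ is $(\sigma^*(b)+o(1))|\Lambda_N|$.
\end{lemma}

\begin{proof}
The restriction of any stationary admissible flow is a competitor on $G_N$. So the expected optimal value is at least $(\sigma^*(b)+o(1))|\Lambda_N|$. On the other hand, as $w$ is integrable, this value divided by $|\Lambda_N|$ converges to $\av{(w-b)j}$ along the subsequence. This proves the first and last claims.

By Lemma \ref{L:smooth}, the same argument applies to the smoothed problem. Here expectations pass to the limit because the law of $q_e^N$ is fixed, $\Phi_q(t)$ is continuous in $t$, and \eqref{E:Phi-int} holds.
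\end{proof}

\subsection{Dependence on the toll}

Let $\mathcal H$ be the Hilbert space of edge functions $\theta$ that are translation equivariant functions of $q$, with norm $\|\theta\|^2=\av{\theta^2/\bar c(q)}$. By \eqref{E:cbar} and Cauchy--Schwarz,
\begin{equation}\label{E:L1}
\av{|\theta|}\le\av{\bar c(q)}^{1/2}\|\theta\|.
\end{equation}

\begin{prop}\label{P:lipschitz}
For every $b$, the stationary smoothed problem of Lemma \ref{L:limit} has a unique maximizer $j^b$, and it is a function of $q$. The map $b\mapsto j^b-j^0$ is Lipschitz from $\R^2$ to $\mathcal H$. The flux $s(b)$ of $j^b$ is Lipschitz in $b$, and every $b$-optimizer has flux $s(b)$.
\end{prop}

\begin{proof}
Let $j,j'$ be maximizers for the tolls $b,b'$, with fluxes $s,s'$. Couple them to be conditionally independent given $q$. Their average is a competitor in both problems. Adding the two resulting inequalities gives
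$$
\av{2\Phi_q\big(\tfrac{j+j'}2\big)-\Phi_q(j)-\Phi_q(j')}\le\tfrac12(b'-b)\cdot(s-s').
$$
By the mean value theorem, there are points $\xi_e$ between $j_e$ and $j'_e$ such that
\begin{equation}\label{E:key}
\av{\frac{(j-j')^2}{c(q,\xi)}}\le2(b'-b)\cdot(s-s'),
\end{equation}
where the quotient is $0$ if $j_e=j_e'$. Taking $b=b'$ shows that conditionally independent maximizers are equal. This proves the first claim. In general, \eqref{E:key}, \eqref{E:cbar} and \eqref{E:L1} give
$$
\|j-j'\|\le2\av{\bar c(q)}^{1/2}|b-b'|,\qquad |s-s'|\le2\av{\bar c(q)}|b-b'|.
$$
Finally, the negative of the flux of any $b$-optimizer is a subgradient of the convex function $\sigma^*$ at $b$. By Lemma \ref{L:limit}, this applies to $-s(b)$. A convex function with a continuous selection of subgradients is differentiable, so $-s(b)$ is the only subgradient.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:concave}]
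We have just seen that $\sigma^*$ has a Lipschitz gradient. Under the Legendre transform, this is equivalent to uniform concavity of $\sigma$.
\end{proof}

\begin{definition}
A toll $b$ is \textbf{regular} if the map $b\mapsto j^b-j^0\in\mathcal H$ is differentiable at $b$ and the derivative $Ds(b)$ is invertible.
\end{definition}

\begin{lemma}\label{L:regular}
Almost every $s\in\cS$ equals $s(b)$ for a regular toll $b$. For such $s$, the optimizers of flux $s$ are exactly the $b$-optimizers.
\end{lemma}

\begin{proof}
At an interior point $s$ of $\cS$, the concave function $\sigma$ has a supergradient $b$. An optimizer of flux $s$ is then a $b$-optimizer, so $s=s(b)$. By Rademacher's theorem for maps into Hilbert space \cite[Chapter 6]{BL}, differentiability fails only on a null set of tolls. Its image under the Lipschitz map $s(\cdot)$ is null. The image of $\{\det Ds=0\}$ is null by the area formula. The second claim holds because $b$-optimizers exist and all have flux $s(b)$.
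\end{proof}

For the remainder of the paper we fix a regular toll $b$, and define
$$
c_e=c(q_e,j^b_e),\qquad \cG=\{e:c_e>0\}=\{e:0<j^b_e<m(q_e)\}.
$$
This network is an equivariant function of i.i.d.\ variables, so it is ergodic under every nonzero translation. Also $\av{c}<\infty$. The next proposition is our only source of information about its connectivity.

\begin{prop}\label{P:flows}
There are stationary integrable flows $\theta^1,\theta^2$, with fluxes $(1,0)$ and $(0,1)$, which are functions of $q$, vanish off $\cG$, and satisfy $\av{\one_{\cG}(\theta^i)^2/c}<\infty$.
\end{prop}

\begin{proof}
For $v\in\R^2$, let $\theta$ be the limit of $(j^{b+tv}-j^b)/t$ in $\mathcal H$ as $t\to0$. By \eqref{E:L1} the convergence also holds in $L^1$, so $\theta$ is a flow of flux $Ds(b)v$.

On an edge with $j^b_e=0$, the difference quotient is nonnegative for $t>0$ and nonpositive for $t<0$. Hence $\theta_e=0$. The same reasoning applies when $j_e^b=m(q_e)$, so $\theta$ vanishes off $\cG$.

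Now apply \eqref{E:key} with $b'=b+tv$ and divide by $t^2$. The right side stays bounded. Along a subsequence the difference quotients converge almost surely, and then $c(q_e,\xi_e)\to c_e$ on $\cG$. Fatou's lemma gives $\av{\one_\cG\theta^2/c}<\infty$. Since $Ds(b)$ is invertible, we can choose $v$ to obtain any flux.
\end{proof}

\subsection{The spanning tree in the limit}

We next pass the second half of Theorem \ref{T:burke} to the limit. Some care is needed because $c(q,t)$ is discontinuous at $t=0$ and $t=m(q)$, so $c^*$ might be positive on edges outside $\cG$. Here and later we use the cutoff functions
$$
\zeta_n(x)=\min\big(1,(2-|x|_\infty/n)_+\big),\qquad\text{which satisfy}\quad\cE(\zeta_n)\le n^{-2}\sum_{e\subset\Lambda_{2n}}c_e.
$$

\begin{prop}\label{P:tree}
All components of $\cG$ are recurrent. In any local limit, the conditional law of $T\cap\cG$ given $q$ is the UST of $(\cG,c)$. Moreover, $0<j_e<u_e$ for all $e\in T\cap\cG$.
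\end{prop}

\begin{proof}
By Lemma \ref{L:limit} and Proposition \ref{P:lipschitz}, we have $j=j^b$. By continuity, $c^*=c$ on $\cG$. Let $\cG^*=\{c^*>0\}\supset\cG$. Since $\av{c^*}<\infty$, the ergodic theorem shows that the $c^*$-energies of the $\zeta_n$ are almost surely bounded. The average of $\zeta_2,\zeta_4,\dots,\zeta_{2^k}$ then has energy $O(1/k)$. So all components of $\cG^*$, and of $\cG$, are recurrent.

\textbf{Step 1: Given $(q,c^*)$, the set $T$ is the UST of $(\cG^*,c^*)$.} Couple the shifted environments so that $(q^N,c^N)\to(q,c^*)$ almost surely, and then sample each $T^N$ from its conditional law. If $e\in T^N$, then $p_e=w_e$, and so
$$
c^N_e\ge \frac{q^N_e\,f(w_e)}{\bar F(w_e)\max g}.
$$
Thus $\p(e\in T^N,\ c_e^N<\eta)\to0$ as $\eta\to0$, uniformly in $N$. For fixed $n$, it follows that with probability tending to $1$, every edge of $T^N$ in $\Lambda_n$ belongs to the set $W$ of edges of $\cG^*$ in $\Lambda_n$.

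On this event, (T3) shows that given $T^N\setminus W$, the set $T^N\cap W$ is the UST of $(W,c^N)$ with some boundary vertices of $\Lambda_n$ identified. It lies stochastically between the wired and free USTs of $(W,c^N)$. Let $N\to\infty$ and then $n\to\infty$, and apply (T4).

\textbf{Step 2: Every edge of $\cG^*\setminus\cG$ is a bridge of $\cG^*$.} First consider such an edge with $0<j_e<1$, so that $q_e=\bar G(j_e)$. By Step 1 and (T2), it belongs to $T$ with positive conditional probability. But edges of $T$ satisfy $q_e=\bar G(j_e)\bar F(w_e)$, and $\bar F(w_e)<1$ almost surely. So there are no such edges.

Now consider an edge of $\cG^*$ with $j_e\in\{0,1\}$. If it is not in $T$, then in the prelimit it is fractional but not free. Its capacity is then equal to $j_e^N$, which lies in $(0,1)$ and approaches $0$ or $1$. Since $\p(u\in(0,\eta)\cup(1-\eta,1))=O(\eta)$, this event is null. So the edge is in $T$ with conditional probability $1$, and by (T2) it lies on no cycle of $\cG^*$.

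Deleting bridges does not change the law of the UST on the other edges. This proves the second claim.

\textbf{Step 3: Edges of $T\cap\cG$ are free.} On $\cG$ we have $0<j_e<1$. By the last part of Lemma \ref{L:density} and the bound $\bar G(j^N_e)\ge q^N_e$,
$$
\p\big(e\in T^N,\ u_e<j^N_e+\eta<1\big)\le\E\min\big(1,\eta\max g/q^N_e\big).
$$
The right side does not depend on $N$ and tends to $0$ with $\eta$. Hence $j_e<u_e$ on $T\cap\cG$.
\end{proof}

\section{The geometry of stationary optimizers}\label{S:geometry}

\subsection{Circuits}

We now use planarity for the first time. Let $A_n=\{x:n<|x|_\infty<2n\}$. Given a constant $C_1$, call the scale $n$ \textbf{good} if $\cE(\zeta_n)\le C_1$, and there is a probability measure $\mathbf P$ on circuits $\Gamma\subset\cG$ that lie in $A_n$ and surround $\Lambda_n$, such that
\begin{equation}\label{E:modulus}
\sum_{e\in\cG}\mathbf P(e\in\Gamma)^2/c_e\le C_1.
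\end{equation}

\begin{lemma}\label{L:good}
There is a deterministic $C_1\ge1$ such that $\p(n\text{ is good})\to1$ as $n\to\infty$.
\end{lemma}

\begin{proof}
The bound on $\cE(\zeta_n)$ follows from the ergodic theorem.

Every planar flow has a stream function on the faces, whose increment across an edge is plus or minus the flow through it. Identify faces with their centres. With suitable signs, the stream functions of $\theta^2$ and $\theta^1$ are the coordinates of a map $\Psi$ from faces to $\R^2$ which has stationary integrable increments and satisfies $\E[\Psi(y)-\Psi(y')]=y-y'$. Normalize it so that $\Psi(y_0)=y_0$ for $y_0=(\frac12,\frac12)$.

By the one-dimensional ergodic theorem, the maximum of $|\Psi(y)-y|$ over faces within distance $2n$ of $y_0$ in its row or column is almost surely $o(n)$. By stationarity, the same estimate holds in probability for the increments along any other prescribed row or column. Consider the two square circuits of faces at radii $1.2n+O(1)$ and $1.8n+O(1)$. It follows that with probability tending to $1$, we have $|\Psi|_\infty<1.4n$ on the inner square and $|\Psi|_\infty>1.6n$ on the outer one.

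On this event, pick $t$ uniformly from $(1.4n,1.6n)$. Consider the edges between the two squares that separate a face with $|\Psi|_\infty\le t$ from a face with $|\Psi|_\infty>t$. They block every dual path from the inner square to the outer one, so they contain a circuit $\Gamma$ around $\Lambda_n$. Since $\Psi$ changes across each of these edges, $\Gamma\subset\cG$. Moreover,
$$
\mathbf P(e\in\Gamma)\le 5\big(|\theta^1_e|+|\theta^2_e|\big)/n.
$$
Now \eqref{E:modulus} follows from Proposition \ref{P:flows} and the ergodic theorem.
\end{proof}

\begin{prop}\label{P:oneend}
Almost surely, $\cG$ has exactly one infinite component $\cG_\infty$, and every finite set is surrounded by a circuit of $\cG_\infty$. The flows $\theta^i\one_{\cG_\infty}$ have the same fluxes as the $\theta^i$. In any local limit, $\cT=T\cap\cG_\infty$ is a spanning tree of $\cG_\infty$ with no bi-infinite path.
\end{prop}

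\begin{proof}
On a finite component of $\cG$, the flow $\theta^i$ is orthogonal to every $v\in\R^2$, since $v$ is a gradient. By the mass transport principle, finite components contribute nothing to the flux. In particular an infinite component exists, almost surely by ergodicity. By Lemma \ref{L:good} there are almost surely infinitely many good scales. Any two infinite components meet the circuits at a large good scale, so they coincide and contain those circuits.

By Proposition \ref{P:tree} and (T4), $\cT$ is a spanning tree of $\cG_\infty$. The faces of $\cG_\infty$ are bounded. At a large good scale, consider the function $y\mapsto\mathbf P(y\text{ is inside }\Gamma)$ on the dual network. It has finite support, equals $1$ at any given face, and has energy at most $C_1$ by \eqref{E:modulus}. Averaging over $k$ good scales with disjoint annuli reduces the energy to $C_1/k$. So the dual network is recurrent. By (T4) and (T5), the dual of the complement of $\cT$ is connected. A bi-infinite path in $\cT$ would disconnect it.
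\end{proof}

Thus each vertex of $\cG_\infty$ starts a unique infinite self-avoiding path in $\cT$, which we call its \textbf{ray}. Any two rays coalesce.

\subsection{Uniqueness of optimizers and geodesics}

\begin{proof}[Proof of Theorem \ref{T:unique}]
By Lemma \ref{L:regular}, it is enough to study $b$-optimizers for regular $b$.

\textbf{Step 1: Uniqueness of the optimizer.} Let $j'$ be any $b$-optimizer, and define $j^N$ from the same environment. Choose $\rho^N$ measurably as in \eqref{E:slack}, and set $r^N=w-\rho^N$. By \eqref{E:gap} and Lemma \ref{L:limit},
$$
\E\sum_{e\in G_N}|r^N_e|\,|j^N_e-j'_e|=o(N^2).
$$
Take a local limit which also records $j'$ and $r^N$, the latter with values in $[-\infty,\infty]$. By stationarity, the law of $(w,u,j')$ is unchanged in the limit. By Fatou's lemma, $j=j'$ outside the set $Y=\{r=0\}$.

The set $Y$ contains $T$. It contains no cycle, since the signed sum of $r^N$ around a cycle equals that of $w$, which is almost surely nonzero. If the flow $j-j'$ were not zero, then its support would have no leaves, and so $Y$ would contain a bi-infinite path. Both halves of this path meet $\cG_\infty$ infinitely often, because of the circuits in Proposition \ref{P:oneend}. Between any two such visits the path must follow $\cT$, as $Y$ is a forest containing $\cT$. This gives a bi-infinite path in $\cT$, a contradiction. Hence $j'=j$.

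Running this argument jointly for two $b$-optimizers that are conditionally independent given $(w,u)$ shows that they are equal. So the optimizer is unique and is a function of $(w,u)$. From now on we realize it as a local limit.

\textbf{Step 2: Geodesics between vertices of $\cG_\infty$.} No closed augmenting path has positive weight. Indeed, such a path would contain an augmenting cycle of positive weight, which would persist in the prelimit and contradict the optimality of $j^N$. Also, distinct self-avoiding paths with the same endpoints almost surely have distinct weights.

By Proposition \ref{P:tree}, every path in $\cT$ is augmenting in both directions. Take any augmenting path between two vertices of $\cG_\infty$ and close it up along $\cT$. We see that its weight is at most that of the path in $\cT$. So the latter is the unique augmenting geodesic between these vertices.

An infinite augmenting geodesic meets $\cG_\infty$ infinitely often, and hence follows a ray from its first visit onwards. So any two of them coalesce, and none is bi-infinite. Two of them with the same starting point are equal, since they coalesce and there are no ties.

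\textbf{Step 3: Existence.} Infinitely many vertices can be reached from $x$ by augmenting paths. Otherwise all edges leaving the reachable set would be saturated and all edges entering it would be empty, which contradicts conservation of flow. So $\cG_\infty$ can be reached from $x$, and there are only finitely many self-avoiding augmenting paths from $x$ that stop on first hitting it.

Define $\phi$ on $\cG_\infty$ so that $\phi(z)-\phi(y)$ is the weight of the path from $y$ to $z$ in $\cT$. Among our finitely many paths, choose one that maximizes its weight minus the value of $\phi$ at its endpoint, and continue it along the ray. By Step 2, the result has maximal weight from $x$ to every vertex of that ray. It is therefore an augmenting geodesic.
\end{proof}

\section{Convergence to $\SLE_2$}\label{S:sle}

\subsection{The random walk}

On the event $0\in\cG_\infty$, let $(X_n)$ be the discrete-time random walk on $(\cG_\infty,c)$ started at $0$, linearly interpolated. We use two results from the literature.

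\begin{theorem}[\cite{KV}, {\cite[Sections 2 and 4]{DFGW}}]\label{T:KV}
Consider stationary ergodic conductances on $\Z^2$ with $\av{c}<\infty$ and a unique infinite component $\cG_\infty$. On the event $0\in\cG_\infty$, the conditional law of $(\delta X_{t/\delta^2})_{t\ge0}$ given the environment converges weakly, in probability, to that of a Brownian motion. Its covariance $\Sigma$ is deterministic, and $v\cdot\Sigma v$ is a fixed positive multiple of
$$
\inf_\psi\av{\one_{\cG_\infty}\,c\,(v+\nabla\psi)^2},
$$
where $\psi$ ranges over bounded stationary vertex functions determined by the environment.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.1]{YY}}]\label{T:YY}
Consider a connected network embedded in the plane with noncrossing straight edges, finitely many vertices in each compact set, and a vertex at $0$. Suppose that along a sequence $\delta\to0$, the walk from $0$, scaled by $\delta$ and stopped on leaving the unit disc, converges in law for $\varrho$ to stopped planar Brownian motion. Then along the same sequence, the loop erasure of its reversal converges to radial $\SLE_2$ from a uniform boundary point.
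\end{theorem}

The loop erasure of the reversed walk has the same law as the reversal of its loop erasure \cite[Section 7.2]{Law91}. So by (T1), Theorem \ref{T:YY} describes a branch of a wired UST.

\begin{lemma}\label{L:nondeg}
For our network, $\Sigma$ is positive definite.
\end{lemma}

\begin{proof}
By Proposition \ref{P:oneend}, $\theta=(v_1\theta^1+v_2\theta^2)\one_{\cG_\infty}$ is an integrable stationary flow of flux $v$. Summation by parts gives $\av{\theta\,\nabla\psi}=0$ for bounded stationary $\psi$. Therefore
$$
|v|^4=\av{\theta(v+\nabla\psi)}^2\le\av{\one_{\cG_\infty}\theta^2/c}\av{\one_{\cG_\infty}c\,(v+\nabla\psi)^2}.
$$
The first factor on the right is finite by Proposition \ref{P:flows}.
\end{proof}

\subsection{From discs to the whole plane}

For a finite set $D\ni0$, let $T_D$ be the UST of $\cG_\infty$ with all vertices outside $D$ identified to one vertex $\partial$. Let $\gamma_D$ be its branch from $0$ to $\partial$. We need to know that the beginning of $\gamma_D$ hardly depends on $D$.

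The idea is that the circuits of Lemma \ref{L:good} force harmonic functions to have small oscillation. We use this twice: first to compare the trees inside a box, and then to compare the points where the branches leave that box.

\begin{prop}\label{P:compare}
Condition on $q$. Suppose that $0\in\cG_\infty$, that the scales $n,2n,\dots,2^kn$ are good, and that $D\supset\Lambda_{2^{k+1}n}$. Stop $\gamma_D$ and the ray from $0$ just before they first leave $\Lambda_n$. Then the total variation distance between their laws is at most $2C_1^2/\sqrt k$.
\end{prop}

\begin{proof}
As $D'\uparrow\Z^2$, the tree $T_{D'}$ converges locally in law to $\cT$. Since the ray is unique, $\gamma_{D'}$ converges to it. So it is enough to compare $\gamma_D$ with $\gamma_{D'}$ for finite $D'\supset D$.

We start with two observations. First, suppose that $h$ has total energy at most $a$ in the $k$ annuli $A_{2n},\dots,A_{2^kn}$. In one of them its energy is at most $a/k$. By \eqref{E:modulus} and Cauchy--Schwarz, that annulus contains a circuit $\Gamma$ with
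\begin{equation}\label{E:osc}
\max_\Gamma h-\min_\Gamma h\le\sum_{e\in\Gamma}|\nabla h(e)|\le\sqrt{C_1a/k}.
\end{equation}
This circuit surrounds $0$, so it lies in $\cG_\infty$. Second, on a finite network, suppose that $h$ is harmonic wherever $\zeta\neq0$. Then $\cE(\zeta^2h,h)=0$, and expanding gives
\begin{equation}\label{E:cacc}
\cE(\zeta h)=\sum_ec_e\,h(e^-)h(e^+)\nabla\zeta(e)^2.
\end{equation}

\textbf{Step 1: The trees inside $\Lambda_n$.} By (T2), $\p(e\in T_D)$ is the sum of $c_e\nabla h(e)^2$ over an $\cE$-orthonormal basis of the functions $h$ vanishing off $D$. Among functions vanishing off $D'$, the orthogonal complement of this space consists of those that are harmonic in $D$. Let $(h_i)$ be an orthonormal basis of the complement. By (T3) we can couple the trees so that $T_D\subset T_{D'}$. The expected number of edges in $\Lambda_n$ on which they differ is then
$$
\sum_i\sum_{e\subset\Lambda_n}c_e\nabla h_i(e)^2\le\sum_i\cE\big(\zeta_n(h_i-h_i(0))\big)\le\cE(\zeta_n)\max_{x\in\Lambda_{2n}}\sum_i\big(h_i(x)-h_i(0)\big)^2,
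$$
by \eqref{E:cacc}. The last sum is the maximum of $(h(x)-h(0))^2$ over functions $h$ of unit energy in the complement. This is at most $C_1/k$, by \eqref{E:osc} and the maximum principle inside $\Gamma$. So the two trees agree in $\Lambda_n$ except with probability at most $C_1^2/k$.

\textbf{Step 2: The exit point.} Let $\tau$ be a configuration of edges in $\Lambda_n$ that has positive probability for both trees, and let $\tau_0$ be its component at $0$. Given $\tau$, the stopped branch is determined by the vertex at which it leaves $\tau_0$. Modify each network by deleting the edges of $\Lambda_n$ that are not in $\tau$ and contracting the other components of $\tau$. By (T1) and (T3), the exit vertex is distributed as the point where the walk from $\partial$ first hits $\tau_0$.

Fix a set of vertices of $\tau_0$. Let $H(x)$ and $H'(x)$ be the probabilities that the walk from $x$ first hits $\tau_0$ in this set, in the modified networks for $D$ and $D'$ respectively. We regard both as functions on the larger network, so that $H=H(\partial)$ off $D$.

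The function $H'$ takes values in $[0,1]$ and is harmonic off $\Lambda_n$, including at $\partial$. By \eqref{E:cacc} with $\zeta=1-\zeta_n$, its energy outside $\Lambda_{2n}$ is at most $C_1$. By \eqref{E:osc} and the maximum principle outside $\Gamma$, all values of $H'$ off $D$ lie in an interval of length $C_1/\sqrt k$.

We claim that $H(\partial)$ lies in the same interval. Let $U(x)$ be the probability that the walk from $x$ leaves $D$ before hitting $\tau_0$. Then $U=0$ on $\tau_0$ and $U=1$ off $D$, so $\cE(H,U)=\cE(H',U)=0$. Also, $U$ is harmonic in $D\setminus\tau_0$, and $H=H'$ on $\tau_0$. Summation by parts gives
$$
0=\cE(H-H',U)=\sum_{x\notin D}\big(H(\partial)-H'(x)\big)\sum_{y\sim x}c_{xy}\big(1-U(y)\big).
$$
The inner sums are nonnegative and not all zero. So $H(\partial)$ is an average of values of $H'$ off $D$, as claimed.

Given $\tau$, the two exit laws are therefore within $C_1/\sqrt k$ in total variation. Together with Step 1, this proves the proposition.
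\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
By Lemma \ref{L:regular} we may take $s=s(b)$ with $b$ regular. Set $M=\Sigma^{-1/2}$, which exists by Lemma \ref{L:nondeg}. Let $\mathcal W$ be the Wasserstein distance for the bounded metric $d$. Write $\nu$ for the law of whole-plane $\SLE_2$, and $\nu_R$ for the law of reversed radial $\SLE_2$ in the disc of radius $R$. For any curve, stopping at radius $r$ is continuous at that curve for all but countably many $r$. So convergence for $\varrho$ implies convergence for $d$.

We first work on the event $0\in\cG_\infty$, where $\gamma_0$ is the ray from $0$. Let $D=\{x:|\delta Mx|<R\}$. Let $\mu_\delta$ and $\mu_{\delta,R}$ be the conditional laws of $\delta M\gamma_0$ and $\delta M\gamma_D$ given $q$. Every sequence $\delta\to0$ has a subsequence along which the convergence in Theorem \ref{T:KV} holds almost surely. Along that subsequence, Theorem \ref{T:YY} applies to the embedding $x\mapsto Mx/R$. Hence for each $R$,
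$$
\mathcal W(\mu_{\delta,R},\nu_R)\to0\quad\text{in probability as }\delta\to0.
$$
Now fix $r$ and $k$, and let $n=\lceil\|M^{-1}\|r/\delta\rceil$. The rescaled curves reach modulus $r$ before the lattice paths leave $\Lambda_n$. If $R$ is large enough in terms of $r$ and $k$, then $D\supset\Lambda_{2^{k+1}n}$ for all small $\delta$. By Lemma \ref{L:good} and Proposition \ref{P:compare}, with probability tending to $1$ we have
$$
\mathcal W(\mu_\delta,\nu)\le e^{-r}+2C_1^2/\sqrt k+\mathcal W(\mu_{\delta,R},\nu_R)+\mathcal W(\nu_R,\nu).
$$
Let $\delta\to0$, then $R\to\infty$, and then $r,k\to\infty$. This shows that $\mu_\delta\to\nu$ in probability.

By stationarity, the same holds for the ray from any fixed $x$, on the event $x\in\cG_\infty$. Now take $x$ to be the first vertex of $\cG_\infty$ in some enumeration of $\Z^2$. Since this choice is a function of $q$, the curve $\delta M(\gamma_x-x)$ converges in law to $\nu$. By Theorem \ref{T:unique}, $\gamma_0$ and $\gamma_x$ differ only in finite initial segments, which do not depend on $\delta$. So $\delta M\gamma_0$ has the same limit.
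\end{proof}

\appendix
\section{The set of fluxes}\label{A:interior}

\begin{lemma}
The set $\cS$ has nonempty interior.
\end{lemma}

\begin{proof}
The set $\cS\subset[0,1]^2$ is convex, contains $0$, and is symmetric under exchanging coordinates. So it is enough to find a flux with $s_1>s_2$. Let $v=(1,-1)$. By taking a limit as in Lemma \ref{L:limit}, it suffices to show that with high probability, the maximum of $\sum_ev_ej_e$ over admissible flows on $G_N$ is at least a constant times $N^2$.

By duality, this maximum equals the minimum of
$$
\sum_eu_e\big(\nabla\psi(e)\big)_+=\int_\R\sum_eu_e\one\big(\psi(e^-)\le t<\psi(e^+)\big)\,dt
$$
over functions $\psi$ on $\Lambda_N$ with $\psi(x)=x_1-x_2$ on the boundary.

Fix $|t|<N$. The boundary of $\{\psi>t\}$ contains a self-avoiding dual path that crosses the box with this set on its right. Its endpoints are within $O(1)$ of the line $x_1-x_2=t$, and its length $\ell$ is at least $N$. Each step up or to the left crosses an edge that is counted in the integrand. The horizontal and vertical displacements of the path agree up to $O(1)$, so there are $\ell/2-O(1)$ such steps.

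The probability that some self-avoiding dual path in the box, of some length $\ell\ge N$, crosses more than $\ell/4$ edges of capacity below $\eta$ is at most
$$
CN^2\sum_{\ell\ge N}8^\ell\,\p(u<\eta)^{\ell/4}.
$$
This tends to $0$ if $\eta$ is small. Off this event, for large $N$ the integrand is at least $\eta N/5$ for all $\psi$ and all $|t|<N$.
\end{proof}

\end{document}
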